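\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{deff}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\title[Non-Uniqueness Induced by Additive Noise]{Non-Uniqueness of Leray
Solutions Induced by Additive Noise, for Every Initial Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that additive white-in-time Gaussian noise can, on its own, destroy the
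uniqueness of Leray solutions to the three-dimensional Navier--Stokes equations.
For each $q<4$ we construct a deterministic vector field $g$, arbitrarily small
in $L^q_tL^2_x$, such that the equations driven by $g\,dW$, with $W$ a single
Brownian motion and no other force, fail to have uniqueness in law. This happens
on every time interval $[0,T]$ and for every initial condition of finite energy,
including the fluid at rest. The conclusion survives the addition of any noise
with bounded energy input, and the exponent $4$ is sharp. The main step is to
excite small scales in such a way that their Reynolds stress averages to a
deterministic force which sustains a weakly unstable self-similar vortex ring.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The three-dimensional Navier--Stokes equations driven by white-in-time noise
have global solutions of finite energy \cite{FG,MR}. As in Leray's deterministic
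theory, these are obtained by compactness, and a basic question is whether their
law is determined by the initial condition and the covariance of the noise. It
has long been hoped that randomness helps \cite{Fla}, and the strong Feller
property of Markov selections \cite{DPD,FR} is evidence in this direction. The
known counterexamples place the source of non-uniqueness outside of the noise:
they leave the energy class, add a specially designed force, or start from a
singular velocity field. In this paper we show that the noise itself can be the
source, and that one choice of noise works for all initial conditions.

\subsection{Motivation}

Albritton, Bru\'e and Colombo \cite{ABC}, building on work of Jia and
\v Sver\'ak \cite{JS} and of Vishik \cite{Vis}, found a force
$f\in L^1_tL^2_x$ under which a fluid at rest has several Leray solutions. The
stochastic counterpart of their problem is obtained by replacing $f\,dt$ with a
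centred Gaussian noise:
\begin{equation}\label{eq:intro}
 du+(u\cdot\nabla u+\nabla p-\Delta u)\,dt=g(t,x)\,dW_t\,,\qquad \Div u=0\,,
 \qquad x\in\R^3\,.
\end{equation}
Here $g$ is deterministic and divergence-free. The noise injects energy at rate
$\frac12\|g(t)\|_{L^2}^2$, so the natural condition is $g\in L^2_tL^2_x$. Our
results (Theorems~\ref{thm:all} and~\ref{thm:sharp}) can be summarised as
follows.

\begin{thm}\label{thm:informal}
Let $2\le q<4$, let $\epsilon\in(0,1)$, and let $W$ be a real Brownian motion.
There is a compactly supported $g$ with $\|g\|_{L^q_tL^2_x}\le\epsilon$ and the
following property. For every divergence-free $u_0\in L^2(\R^3)$ and every
$T>0$, \eqref{eq:intro} has a continuum of Leray solutions starting from $u_0$
whose laws on $[0,T]$ are at mutual total variation distance at least
$1-\epsilon$. No $g\in L^4_tL^2_x$ has this property.
\end{thm}

The closest earlier results are the following. Hofmanov\'a, Zhu and Zhu
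\cite{HZZ1} proved non-uniqueness in law by convex integration, for solutions
which are not in the Leray class. Within that class, Bru\'e, Jin, Li and Zhang
\cite{BJLZ} treated additive noise, and \cite{HZZ2} treated linear
multiplicative noise. In both works the equation contains an additional force,
modelled on that of \cite{ABC}, which is responsible for the instability. For
the deterministic equations, \cite{HZZ2} also obtains non-uniqueness from any
initial condition, with a force that depends on it. Hou, Wang and Yang
\cite{HWY} gave a computer-assisted proof of non-uniqueness without any force,
for a particular singular initial condition.

In Theorem~\ref{thm:informal} there is no auxiliary force, the initial condition
may be smooth or zero, and $g$ does not depend on it. The proof does not use a
computer. We also obtain distinct solutions which are adapted to the same
Brownian motion and satisfy the energy \emph{equality} up to a positive stopping
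time (Theorem~\ref{thm:main}).

\subsection{Proof Strategy}

One might try to absorb the force of \cite{ABC} into the noise by Girsanov's
theorem. For a noise with the scaling of that force, however, the required drift
is of size $t^{-1/2}$, which is not square integrable. We generate the force
through the nonlinearity instead.

Suppose that the noise acts on a wave packet $p(x)$ of very high frequency
$\lambda$. The linear response is close to $z=\zeta(t)p(x)$, where $\zeta$ is an
Ornstein--Uhlenbeck process with correlation time $\lambda^{-2}$. The field $z$
is small in weak norms, but $z\otimes z$ is not. In its Wiener chaos
decomposition
\[
 z\otimes z=\E[\zeta^2]\,p\otimes p+(\zeta^2-\E[\zeta^2])\,p\otimes p
\]
the second term averages out in time, while the low-frequency part of the first
can be prescribed. The large scales therefore feel a deterministic force. The
argument has five steps.
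\begin{enumerate}
\item Lower the amplitude of the vortex ring of \cite{ABC} until its instability
grows like $t^a$, with $a>0$ very small.
\item Write the force which sustains the ring, up to a gradient, as the
divergence of the Reynolds stress of nine wave packets.
\item Excite these packets at frequency $t^{-1/2-\kappa}$. This costs
$\|g(t)\|_{L^2}\lesssim t^{-1/4-\kappa}$ and reproduces the force up to a
relative error $t^{\kappa/16}$.
\item Since this error is much smaller than $t^a$, solve for the correction by
integrating \emph{forward} from $t=0$. The solution is then adapted, and the
amplitude of the unstable mode is a free parameter.
\item Repeat this burst of noise at the times $j^{-1/2}$. The energy inequality
forces the fluid to be regular at the start of one of the bursts with high
probability, whatever its initial state.
\end{enumerate}

Several of these ingredients have a history. Tuning an amplitude to make an
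instability weak goes back to \cite{JS}. Producing a prescribed stress by fast
oscillations is the basic device of convex integration \cite{DLS}, and a related
device is used in control theory \cite{AS}. Coiculescu and Palasek \cite{CP}
used the stress of viscously decaying oscillations to prove non-uniqueness from
critical data. Our corrector for the oscillations in time is of the type used by
Cheskidov and Luo \cite{CL}. Only one step of oscillation is needed here, and
the noise pays for the energy that it dissipates. This is why our solutions
remain in the Leray class.

\subsection{Related Problems}

Our coefficient $g$ depends on time. We do not settle uniqueness for smooth data
and a time-independent coefficient. By Theorem~\ref{thm:sharp}, solutions cannot
separate instantly in that setting, so a different mechanism would be needed.
Noise of transport type can have the opposite effect to the one found here and
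prevent blow-up, see for example \cite{Agr}.

For the two-dimensional Euler equations with unbounded vorticity, the force in
Vishik's theorem has recently been removed \cite{Choi,Coi,HQSZ}, again at the
price of singular initial data. Our construction does not apply to that problem,
because the wave packets carry much more vorticity than the flow they sustain.

\subsection{Outline}

Section~\ref{sec:setup} contains the definitions and the main theorem, which
describes a single burst of noise. In Section~\ref{sec:applications} we deduce
non-uniqueness in law and prove that the exponent $4$ is sharp. The main theorem
is proved in Section~\ref{sec:main} from two lemmas. The one which constructs
the noise is proved in Section~\ref{sec:noise}. The other is proved in
Section~\ref{sec:appendix}, together with some standard auxiliary facts.

\section{Main Theorem}\label{sec:setup}

Let $H$ be the space of divergence-free fields in $L^2(\R^3;\R^3)$, with norm
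$\|\cdot\|$. Let $\Pi$ be the Leray projection and $\HS$ the space of
Hilbert--Schmidt operators from $\ell^2$ to $H$. A \emph{stochastic basis} is a
filtered probability space, satisfying the usual conditions, with a sequence
$W=(W^k)_{k\ge1}$ of independent Brownian motions for its filtration
$(\mathcal F_t)$. For a deterministic $\Sigma\in L^2_\loc([0,\infty);\HS)$ we
consider
\begin{equation}\label{eq:NS}
 du=\bigl(\Delta u-\Pi\Div(u\otimes u)\bigr)\,dt+\Sigma(t)\,dW_t\,,\qquad
 u(0)=u_0\,,
\end{equation}
tested against divergence-free fields in $C_c^\infty(\R^3)$.

\begin{deff}
A \emph{Leray solution} consists of a stochastic basis and an adapted process
$u$, weakly continuous in $H$ and with paths in $L^2_\loc([0,\infty);H^1)$, which
solves \eqref{eq:NS} and almost surely satisfies, for all $t$,
\begin{equation}\label{eq:energy}
 \|u(t)\|^2+2\int_0^t\|\nabla u\|^2ds\le\|u_0\|^2+\int_0^t\|\Sigma\|_{\HS}^2\,ds
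 +2\int_0^t\ip{u,\Sigma\,dW}\,.
\end{equation}
Given a stochastic basis and a stopping time $\sigma$, an \emph{energy solution
on $[0,\sigma]$} is an adapted process with paths in
$C([0,\sigma];H)\cap L^2(0,\sigma;H^1)$ which solves \eqref{eq:NS} and satisfies
\eqref{eq:energy} with equality for $t\le\sigma$.
\end{deff}

Our noise will have the form
\begin{equation}\label{eq:Sigma}
 \Sigma\,dW=g\,dW^1+G\,dW\,,\qquad G\in L^\infty([0,\infty);\HS)\,,
\end{equation}
where $g$ is to be constructed and $G$ is an arbitrary deterministic background.
We tell solutions apart by their behaviour in similarity variables.

\begin{deff}
Given $\bar U,\varphi\in C_c^\infty(\R^3;\R^3)$, $t>0$ and $u\in H$, we set
\[
 \Lambda_t(u)\coloneqq\int_{\R^3}\bigl(\sqrt t\,u(\sqrt t\,\xi)-\bar U(\xi)\bigr)
 \cdot\varphi(\xi)\,d\xi\,.
\]
\end{deff}

\begin{thm}\label{thm:main}
Let $\kappa\in(0,\frac14)$. There exist $\bar U,\varphi\in C_c^\infty$, $a,C>0$
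and $\omega\in\R$ such that the following holds. For every $h\in(0,1)$ there is
a divergence-free $g\in C^\infty((0,\infty)\times\R^3)$, supported in
$\{t\le h,\ |x|\le C\sqrt t\}$, with
\begin{equation}\label{eq:g-size}
 \|g(t)\|\le Ct^{-1/4-\kappa}
\end{equation}
and with the property below.

Fix $\Sigma$ as in \eqref{eq:Sigma}, $M\ge0$, and a stochastic basis. There is a
stopping time $\sigma$, with $0<\sigma\le h$ almost surely, such that for every
$\mathcal F_0$-measurable $u_0\in H$ with $\|u_0\|_{L^4}\le M$ and every
$\alpha\in[0,1]$, there is an energy solution $u^\alpha$ on $[0,\sigma]$
satisfying
\begin{equation}\label{eq:signature}
 \bigl|\Lambda_t(u^\alpha(t))-\alpha\,t^a\cos(\omega\ln t)\bigr|\le Ct^{3a/2}\,,
 \qquad 0<t\le\sigma\,.
\end{equation}
It is adapted to the augmented filtration generated by $u_0$ and $W$.
\end{thm}

We prove this in Section~\ref{sec:main}.

\begin{rem}\label{rem:distinct}
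A path can satisfy \eqref{eq:signature} for at most one $\alpha$, since
$\limsup_{t\to0}\cos(\omega\ln t)=1$. Thus the $u^\alpha$ are almost surely
distinct on every interval $[0,s]$. This already applies when $u_0=0$ and $G=0$.
\end{rem}

\section{Applications}\label{sec:applications}

We continue local solutions by means of Leray's regularisation
\begin{equation}\label{eq:mollified}
 du=\bigl(\Delta u-\Pi\bigl((\rho_N*u)\cdot\nabla u\bigr)\bigr)\,dt+\Sigma\,dW\,,
\end{equation}
where $\rho_N$ is a standard mollifier at scale $1/N$. This equation is globally
well posed in $H$ and satisfies \eqref{eq:energy} with equality. By
Lemma~\ref{lem:compact}, processes which switch between \eqref{eq:NS} and
\eqref{eq:mollified} converge in law, along a subsequence, to a Leray solution in
\[
 \CX\coloneqq C([0,\infty);H^{-1}_\loc)\cap L^2_\loc([0,\infty)\times\R^3)\,.
\]
For $T_0\ge0$ and $s>0$, let $\CC_\alpha(T_0,s)$ be the set of $u\in\CX$ such
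that $u(T_0+t)$ satisfies the inequality in \eqref{eq:signature} for all
$t\in(0,s]$. These sets are closed, and they are disjoint for different $\alpha$
by Remark~\ref{rem:distinct}. We also write
\[
 y_G(t)\coloneqq\int_0^te^{(t-s)\Delta}G(s)\,dW_s\,.
\]
Since $G$ is bounded and $\|e^{s\Delta}\|_{L^2\to H^{3/4}}\lesssim s^{-3/8}$ for
$s\le1$, the factorisation method \cite[Ch.~5]{DPZ} shows that $y_G$ has
continuous paths in $H^{3/4}\subset L^4$.

\subsection{Regular Initial Conditions}

\begin{thm}\label{thm:rest}
Let $\Sigma$ be as in Theorem~\ref{thm:main} and let $u_0\in H\cap L^4$. There
is a family of Leray solutions starting from $u_0$, indexed by $[0,1]$, whose
laws on every interval $[0,T]$ are mutually singular.
\end{thm}

\begin{proof}
Continue $u^\alpha$ after time $\sigma$ by solving \eqref{eq:mollified}, and let
$\mu_\alpha$ be a limiting law given by Lemma~\ref{lem:compact}. By the
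portmanteau theorem, $\mu_\alpha(\CC_\alpha(0,s))\ge\Prb(\sigma\ge s)$. Hence
$\mu_\alpha$ gives full measure to $\bigcup_{0<s\le T}\CC_\alpha(0,s)$, and these
sets are pairwise disjoint.
\end{proof}

\subsection{Arbitrary Initial Conditions}

We normalise the total variation distance as $\sup_A|\mu(A)-\nu(A)|$.

\begin{thm}\label{thm:all}
Let $2\le q<4$ and $\epsilon>0$. There is a divergence-free $g$, with compact
support in $[0,1]\times\R^3$ and $\|g\|_{L^q_tL^2_x}\le\epsilon$, such that the
following holds. For every $G$ as in \eqref{eq:Sigma}, every $u_0\in H$ and all
$T,\delta>0$, there is a family of Leray solutions starting from $u_0$, indexed
by $[0,1]$, whose laws on $[0,T]$ are at mutual total variation distance at least
$1-6\delta$.
\end{thm}

\begin{rem}
The background $G$ may be time-independent with dense range, so non-degeneracy of
the noise does not restore uniqueness. Since bounded coefficients are dense, the
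coefficients for which uniqueness in law fails for every $u_0\in H$ are dense in
$L^q(0,1;\HS)$.
\end{rem}

\begin{proof}
Choose $\kappa>0$ with $q(\frac14+\kappa)<1$. For $j\ge2$ set
\[
 T_j\coloneqq j^{-1/2}\,,\qquad \ell_j\coloneqq\tfrac12(T_j-T_{j+1})\,,\qquad
 J_j\coloneqq[T_j-\ell_j,T_j]\,.
\]
The sequence $\ell_j$ is decreasing and comparable to $j^{-3/2}$, so
\begin{equation}\label{eq:diverge}
 \sum_j\ell_j^{2/3}=\infty\,.
\end{equation}
Let $g_j$ be given by Theorem~\ref{thm:main}, with $h=h_j\le\ell_j$ so small that
$\|g_j\|_{L^q_tL^2_x}\le2^{-j}\epsilon$. This is possible by \eqref{eq:g-size}.
Extend $g_j$ by zero to $t\le0$ and set $g(t)\coloneqq\sum_jg_j(t-T_j)$. The
bursts occupy disjoint time intervals, and $g=0$ on every $J_j$.

Let $u^N$ solve \eqref{eq:mollified} from $u_0$. We first find a time $T_j$ at
which it is likely to be bounded in $L^4$, uniformly in $N$. For $s\le t$ in
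$J_j$, the mild formulation and the bound
$\|e^{t\Delta}\Pi\Div\|_{L^2\to L^4}\lesssim t^{-7/8}$ give
\begin{equation}\label{eq:kato}
 \|u^N(t)\|_{L^4}\le\|u^N(s)\|_{L^4}+Y_*
 +C_1\ell_j^{1/8}\sup_{[s,t]}\|u^N\|_{L^4}^2\,,
\end{equation}
where $Y_*\coloneqq2\sup_{[0,1]}\|y_G\|_{L^4}$ and $C_1$ is universal. If
$u^N(s)\in L^4$, the same formula shows that $u^N$ is continuous in $L^4$ on
$[s,T_j]$, because $(\rho_N*u^N)\otimes u^N\in L^\infty_tL^2_x$. Set
$c\coloneqq(16C_1)^{-1}$. A continuity argument in \eqref{eq:kato} yields
\begin{equation}\label{eq:bootstrap}
 \max\bigl(\|u^N(s)\|_{L^4},Y_*\bigr)\le c\ell_j^{-1/8}
 \quad\Longrightarrow\quad\|u^N(T_j)\|_{L^4}\le4c\ell_j^{-1/8}\,.
\end{equation}

Since $\|u\|_{L^4}^{8/3}\lesssim\|u\|^{2/3}\|\nabla u\|^2$, the moment bound
\eqref{eq:moments} gives $\sup_N\E\int_0^1\|u^N\|_{L^4}^{8/3}dt<\infty$. By
Fatou's lemma and \eqref{eq:diverge}, there are arbitrarily large $j$ for which
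\[
 \liminf_{N\to\infty}\E\int_{J_j}\|u^N\|_{L^4}^{8/3}\,dt
 <\delta\,c^{8/3}\ell_j^{2/3}\,.
\]
Fix such a $j$ with $T_j+\ell_j\le T$ and $\Prb(Y_*>c\ell_j^{-1/8})\le\delta$.
Along a subsequence of $N$, Markov's inequality shows that with probability at
least $1-\delta$ some $s\in J_j$ satisfies $\|u^N(s)\|_{L^4}\le c\ell_j^{-1/8}$.
By \eqref{eq:bootstrap}, the event
\[
 \Omega_N\coloneqq\{\|u^N(T_j)\|_{L^4}\le M\}\,,\qquad M\coloneqq4c\ell_j^{-1/8}\,,
\]
then has probability at least $1-2\delta$.

Now apply Theorem~\ref{thm:main} with time origin $T_j$ and initial condition
$1_{\Omega_N}u^N(T_j)$. The stopping time $\sigma\le h_j$ depends on neither $N$
nor $\alpha$. Fix $s_0\in(0,\ell_j]$ with $\Prb(\sigma<s_0)\le\delta$. Off
$\Omega_N$, let $u^{N,\alpha}=u^N$. On $\Omega_N$, let $u^{N,\alpha}$ follow
$u^N$ until $T_j$, then $u^\alpha$ until $T_j+\sigma$, and then solve
\eqref{eq:mollified} again. Then
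$\Prb(u^{N,\alpha}\in\CC_\alpha(T_j,s_0))\ge1-3\delta$. By
Lemma~\ref{lem:compact} and the portmanteau theorem, some Leray solution obeys
the same bound. The sets $\CC_\alpha(T_j,s_0)$ are disjoint and depend only on
the path on $[0,T]$, which proves the claim.
\end{proof}

\subsection{Sharpness of the Exponent}

The next statement is a version of the classical Fujita--Kato and Prodi--Serrin
arguments. Together with Theorem~\ref{thm:all}, it proves
Theorem~\ref{thm:informal}.

\begin{thm}\label{thm:sharp}
Let $\Sigma\in L^4_\loc([0,\infty);\HS)$ and $u_0\in H\cap H^1$. There are a
stopping time $\sigma>0$ and an energy solution $\tilde u$ on $[0,\sigma]$, both
measurable functions of $W$, such that every Leray solution equals $\tilde u$ on
$[0,\sigma]$. In particular, the laws on $[0,T]$ of any two Leray solutions are
within total variation distance $\Prb(\sigma<T)$, which tends to $0$ with $T$.
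\end{thm}

\begin{proof}
We work on $[0,1]$ and set $y=e^{t\Delta}u_0+y_\Sigma$. By Plancherel's theorem,
\[
 \phi(t)\coloneqq\E\|\nabla y_\Sigma(t)\|^2
 =\int_0^t\!\!\int|k|^2e^{-2(t-s)|k|^2}\,\nu_s(dk)\,ds\,,
\]
where $\nu_s$ is a positive measure of mass $\|\Sigma(s)\|_\HS^2$. For $f\ge0$
we therefore have $\int f\phi\lesssim\int f^*\|\Sigma\|_\HS^2$, with $f^*$ the
Hardy--Littlewood maximal function. By duality $\phi\in L^2$. Since $y_\Sigma$ is
Gaussian, it follows that $y\in L^4_tH^1$ almost surely.

The map $(u,v)\mapsto\int_0^te^{(t-s)\Delta}\Pi\Div(u\otimes v)\,ds$ is bounded
from $(L^4_t\dot H^1)^2$ to $L^4_t\dot H^1\cap L^\infty_t\dot H^{1/2}$, see
\cite[Sec.~5.2]{BCD}. Let $\sigma\le1$ be the first time at which
$\|y\|_{L^4(0,t;\dot H^1)}$ reaches a small universal constant, or $1$ if there
is none. Picard iteration gives an adapted mild solution $\tilde u$ on
$[0,\sigma]$ which lies in $L^4_tL^6\cap L^4_tL^3\subset L^4_tL^4$. By
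Lemma~\ref{lem:L4} it is an energy solution.

Let $u$ be a Leray solution and $w=u-\tilde u$. Apply It\^o's formula to
$\ip{\rho_N*u,\tilde u}$ and let $N\to\infty$. The cubic terms converge because
$u\in L^4_tL^3$, $\tilde u\in L^4_tL^6$ and $\nabla u,\nabla\tilde u\in L^2_tL^2$.
Subtract twice the resulting identity from the sum of the energy relations for
$u$ and $\tilde u$. All terms containing $\Sigma$ cancel, and for $t\le\sigma$
\[
 \|w(t)\|^2+2\int_0^t\|\nabla w\|^2\le2\int_0^t\ip{w\cdot\nabla w,\tilde u}
 \le\int_0^t\bigl(\|\nabla w\|^2+C\|\tilde u\|_{L^6}^4\|w\|^2\bigr)\,.
\]
Gronwall's inequality gives $w=0$.
\end{proof}

\section{Proof of Main Theorem}\label{sec:main}

We use the similarity variables $\tau=\ln t$ and $\xi=x/\sqrt t$. Capital letters
denote rescaled fields: a velocity is written $v=t^{-1/2}V(\tau,\xi)$ and a force
$r=t^{-3/2}R(\tau,\xi)$. Thus
\begin{equation}\label{eq:scaling}
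 \|v(t)\|=t^{1/4}\|V(\tau)\|\,,\qquad
 \|v(t)\|_{L^4}=t^{-1/8}\|V(\tau)\|_{L^4}\,,
\end{equation}
and $\partial_t-\Delta$ becomes $\partial_\tau-L_0$, where
$L_0\coloneqq\Delta+\frac12(1+\xi\cdot\nabla)$. We write
\[
 \CB(U,V)\coloneqq-\tfrac12\Pi\Div(U\otimes V+V\otimes U)
\]
and record that
\begin{equation}\label{eq:B}
 \|\CB(U,V)\|_{H^{-9/8}}\lesssim\|U\otimes V\|_{H^{-1/8}}
 \lesssim\|U\|_{L^4}\|V\|_{L^4}\,,\qquad \|V\|_{L^4}\lesssim\|V\|_{H^{3/4}}\,.
\end{equation}

The first lemma provides a profile whose instability is as weak as we like.

\begin{lem}\label{lem:profile}
For every $a_0>0$ there are $a\in(0,a_0]$, $\omega\in\R$, and a divergence-free
$\bar U\in C_c^\infty$, axisymmetric without swirl, with the following
properties. The semigroup $S$ generated by $L\coloneqq L_0+2\CB(\bar U,\cdot)$ on
divergence-free fields satisfies
\begin{equation}\label{eq:semigroup}
 \|S(\tau)\|_{H^{-9/8}\to H^{3/4}}\lesssim(1+\tau^{-15/16})\,e^{5a\tau/4}\,,
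 \qquad\tau>0\,,
\end{equation}
and $S(\tau)\eta=e^{(a+i\omega)\tau}\eta$ for some nonzero complex
divergence-free field $\eta\in\bigcap_kH^k$.
\end{lem}

Its proof is in Section~\ref{sec:appendix}. From now on we set
$b\coloneqq\kappa/16$, apply the lemma with $a_0=b/2$, and let
\[
 F\coloneqq-L_0\bar U+\Div(\bar U\otimes\bar U)\in C_c^\infty
\]
be the force which keeps $\bar U$ steady in similarity variables. Implicit
constants may depend on $\kappa$ and on these choices. They are deterministic and
do not depend on $h$, $G$, $M$, $u_0$ or $\alpha$.

The second lemma says that the response to a suitable noise is weakly small,
while its self-interaction equals $\Pi F$ on average.

\begin{lem}\label{lem:noise}
For every $h\in(0,1)$ there is a field $g$ with the regularity, support and size
stated in Theorem~\ref{thm:main}, for which the following holds. There are
divergence-free processes $z,r$ and a scalar process $\Theta$, adapted to $W^1$,
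smooth in $x$ and continuous for $t>0$, such that
\begin{equation}\label{eq:z}
 dz=(\Delta z+r)\,dt+g\,dW^1\,,\qquad t>0\,.
\end{equation}
Moreover, there is a stopping time $\sigma_0\in(0,h]$ such that for
$0<t\le\sigma_0$ and all $V\in H^{1/8}$,
\begin{gather}
 \|Z\|+\|Z\|_{L^4}\lesssim t^{-b/2}\,,\label{eq:Z-strong}\\
 \|Z\|_{H^{-1/8}}\lesssim t^b\,,\qquad
 \|Z\otimes V\|_{H^{-1/8}}\lesssim t^b\|V\|_{H^{1/8}}\,,\label{eq:Z-weak}\\
 \|R\|_{H^{-9/8}}+\|\CB(Z,Z)-\Theta\,\Pi F\|_{H^{-9/8}}\lesssim t^b\,,
 \label{eq:Z-stress}\\
 |m(t)|\le t^{4b}\,,\qquad\text{where}\quad
 m(t)\coloneqq\frac1t\int_0^t(\Theta(s)-1)\,ds\,.\label{eq:m}
\end{gather}
\end{lem}

We prove this in Section~\ref{sec:noise}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a real $\varphi\in C_c^\infty$ with $\int\eta\cdot\varphi\ne0$, and
multiply $\eta$ by a complex number so that this integral is $1$. Let
$y\coloneqq e^{t\Delta}u_0+y_G$. For a constant $t_*\in(0,1)$ to be chosen, set
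\[
 \sigma\coloneqq t_*\wedge\sigma_0\wedge
 \inf\bigl\{t>0\bigm|t^{1/8}(M+\|y_G(t)\|_{L^4})>t^{4b}\bigr\}\,.
\]
This stopping time is almost surely positive because $4b<\frac18$. By
\eqref{eq:scaling} and \eqref{eq:m}, the field $\Psi\coloneqq Y+m\,\Pi F$
satisfies
\begin{equation}\label{eq:Psi}
 \|\Psi\|_{L^4}\lesssim t^{4b}\,,\qquad t\le\sigma\,.
\end{equation}

\emph{The equation for the correction.} By \eqref{eq:z}, the process $u=y+z+v$
solves \eqref{eq:NS} for $t>0$ if
\[
 \partial_\tau V=L_0V+\CB(U,U)-R\,.
\]
We look for $V=\bar U+m\,\Pi F+\Phi$, so that $U=\bar U+Z+\Psi+\Phi$. We have
$L_0\bar U+\CB(\bar U,\bar U)=-\Pi F$ and $\partial_\tau m=\Theta-1-m$, and $L_0$
commutes with $\Pi$. The equation therefore becomes
\begin{equation}\label{eq:Phi}
 \partial_\tau\Phi=L\Phi+\mathcal N(\Phi)\,,\qquad
 \mathcal N(\Phi)\coloneqq\CB(\Phi,\Phi)+2\CB(Z+\Psi,\Phi)+\CE\,,
\end{equation}
where
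\begin{align*}
 \CE\coloneqq{}&\bigl(\CB(Z,Z)-\Theta\,\Pi F\bigr)-R+m\,\Pi(1+L_0)F\\
 &+2\CB(\bar U,Z)+\CB(\Psi,2\bar U+2Z+\Psi)\,.
\end{align*}
By \eqref{eq:B}, Lemma~\ref{lem:noise} and \eqref{eq:Psi}, for $t\le\sigma$ we
have
\begin{equation}\label{eq:errors}
 \|\CE\|_{H^{-9/8}}\lesssim t^b\le e^{2a\tau}\,,\qquad
 \|\CB(Z+\Psi,\Phi)\|_{H^{-9/8}}\lesssim e^{2a\tau}\|\Phi\|_{H^{3/4}}\,.
\end{equation}

\emph{The fixed point.} The field
$\Phi_0\coloneqq\operatorname{Re}(e^{(a+i\omega)\tau}\eta)$ solves
$\partial_\tau\Phi_0=L\Phi_0$. Hence $\Phi=\alpha\Phi_0+\Phi_1$ solves
\eqref{eq:Phi} whenever $\Phi_1$ is a fixed point of
\[
 (\mathcal T\Phi_1)(\tau)\coloneqq\int_{-\infty}^\tau S(\tau-s)\,
 \mathcal N(\alpha\Phi_0+\Phi_1)(s)\,ds\,.
\]
For each realisation, consider the continuous divergence-free
$\Phi_1\colon(-\infty,\ln\sigma]\to H^{3/4}$ with
\[
 \|\Phi_1\|_*\coloneqq\sup_{\tau\le\ln\sigma}e^{-3a\tau/2}
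 \|\Phi_1(\tau)\|_{H^{3/4}}\le1\,.
\]
On this ball, \eqref{eq:B} and \eqref{eq:errors} give
\begin{align*}
 \|\mathcal N(\alpha\Phi_0+\Phi_1)(s)\|_{H^{-9/8}}&\lesssim e^{2as}\,,\\
 \|\mathcal N(\alpha\Phi_0+\Phi_1)(s)-\mathcal N(\alpha\Phi_0+\Phi_1')(s)
 \|_{H^{-9/8}}&\lesssim e^{5as/2}\|\Phi_1-\Phi_1'\|_*\,.
\end{align*}
The singularity in \eqref{eq:semigroup} is integrable and $2a>5a/4$, so
\[
 \|\mathcal T\Phi_1\|_*\lesssim t_*^{a/2}\,,\qquad
 \|\mathcal T\Phi_1-\mathcal T\Phi_1'\|_*\lesssim t_*^a\,\|\Phi_1-\Phi_1'\|_*\,.
\]
For a small deterministic $t_*$, the map $\mathcal T$ is thus a contraction of the
ball. The value of each Picard iterate at time $\tau$ involves only $u_0$ and the
noise up to time $e^\tau$, so the fixed point is adapted.

\emph{Conclusion.} Let $u^\alpha$ be the resulting velocity. It is continuous in
$H$ and solves \eqref{eq:NS} on $(0,\sigma]$. By \eqref{eq:scaling} and
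\eqref{eq:Z-strong},
\[
 \|u^\alpha(t)-y(t)\|\lesssim t^{1/4-b/2}\,,\qquad
 \|u^\alpha(t)\|_{L^4}\lesssim t^{-1/8-b/2}\,.
\]
Hence $u^\alpha(t)\to u_0$ in $H$ as $t\to0$, and
$u^\alpha\in L^4((0,\sigma)\times\R^3)$. By Lemma~\ref{lem:L4} it is an energy
solution. Finally,
\[
 \Lambda_t(u^\alpha(t))=\alpha\,t^a\cos(\omega\ln t)+\ip{Z+\Psi+\Phi_1,\varphi}\,.
\]
The last term is $O(t^{3a/2})$ by \eqref{eq:Z-weak}, \eqref{eq:Psi} and
$\|\Phi_1\|_*\le1$. This proves \eqref{eq:signature}.
\end{proof}

\section{Generation of a Mean Force by Noise}\label{sec:noise}

This section is devoted to Lemma~\ref{lem:noise}. The field $F$ has mean zero,
because a compactly supported divergence-free field does. It is also
axisymmetric without swirl, so $\xi\times F$ is azimuthal and integrates to zero.
By Lemma~\ref{lem:stress}, there are unit vectors $d_1,\dots,d_9$ and real
functions $A_1,\dots,A_9\in C_c^\infty$ with
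\begin{equation}\label{eq:stress}
 -\Pi\Div\sum_{j=1}^9A_j^2\,d_j\otimes d_j=\Pi F\,.
\end{equation}

\subsection{Construction of the noise}

Choose unit vectors $k_j\perp d_j$ with $k_i\ne\pm k_j$ for $i\ne j$. Choose
$\chi\in C_c^\infty((-1,1))$ with $\sum_{n\in\mathbb Z}\chi(\cdot+n)^2=1$, and an
integer $n_0$ with $e^{1-n_0}\le h$. For $n\ge n_0$ set
\[
 \chi_n(t)\coloneqq\chi(\ln t+n)\,,\qquad\lambda_n\coloneqq e^{(1/2+\kappa)n}\,,
 \qquad\mu_n(t)\coloneqq\lambda_n\sqrt t\,.
\]
The cutoff $\chi_n$ is supported in $I_n\coloneqq(e^{-n-1},e^{-n+1})$, on which
$\mu_n\asymp t^{-\kappa}$. Each $t$ lies in at most two of these intervals, and
$\sum_{n\ge n_0}\chi_n^2=1$ for $t\le e^{-n_0}$. Define the wave packets
\[
 p_n(t,x)\coloneqq\frac{\sqrt2\,\chi_n(t)}{\lambda_n\sqrt t}\sum_{j=1}^9
 \curl\Bigl(A_j\Bigl(\frac x{\sqrt t}\Bigr)\sin(\lambda_nk_j\cdot x)\,
 d_j\times k_j\Bigr)
\]
and the Ornstein--Uhlenbeck processes
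\[
 d\zeta_n=-\lambda_n^2\zeta_n\,dt+\sqrt2\,\lambda_n\,dW^1\,,\qquad\zeta_n(0)=0\,.
\]
With all sums running over $n\ge n_0$, we set
\begin{align*}
 g&\coloneqq\sqrt2\sum\lambda_np_n\,,& z&\coloneqq\sum\zeta_np_n\,,\\
 r&\coloneqq\sum\zeta_n(\partial_t-\Delta-\lambda_n^2)p_n\,,&
 \Theta&\coloneqq\sum\chi_n^2\zeta_n^2\,.
\end{align*}
Equation \eqref{eq:z} follows from the product rule.

Since $k_j\times(d_j\times k_j)=d_j$, the rescaled packets are
\begin{equation}\label{eq:P}
 P_n=\sum_{j,\pm}e^{\pm i\mu_nk_j\cdot\xi}\,Q_{n,j}^\pm\,,\qquad
 Q_{n,j}^\pm\coloneqq\frac{\chi_n}{\sqrt2}
 \Bigl(A_jd_j\pm\frac{\nabla A_j\times(d_j\times k_j)}{i\mu_n}\Bigr)\,.
\end{equation}
The amplitudes $Q^\pm_{n,j}$ and $\partial_\tau Q^\pm_{n,j}$ are supported in a
fixed ball and are bounded in every $C^k$, uniformly in $n$ and $\tau$. In
particular $\|p_n(t)\|\lesssim t^{1/4}$. As $\lambda_n\asymp t^{-1/2-\kappa}$ on
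$I_n$, the field $g$ has the required support and satisfies \eqref{eq:g-size}.

\subsection{Averaging in time}

\begin{lem}\label{lem:time}
Almost surely, $\sup_{I_n}|\zeta_n|\le e^{bn/4}$ for all large $n$, and
$m(t)=O(t^{\kappa/2})$ as $t\to0$.
\end{lem}

\begin{proof}
In the time variable $\lambda_n^2t$, the process $\zeta_n$ is an
Ornstein--Uhlenbeck process whose law does not depend on $n$. Its supremum over a
unit interval has moments bounded uniformly in the position of the interval.
Summing over such intervals, for every $p\ge1$ we get
\begin{equation}\label{eq:sup}
 \E\sup_{t\le e^{1-n}}|\zeta_n(t)|^p\le C_p\,e^{2\kappa n}\,.
\end{equation}
Taking $p$ large, the first claim follows from the Borel--Cantelli lemma.

By It\^o's formula,
\[
 D_n(t)\coloneqq\int_0^t(\zeta_n^2-1)\,ds=-\frac{\zeta_n(t)^2}{2\lambda_n^2}
 +\frac{\sqrt2}{\lambda_n}\int_0^t\zeta_n\,dW^1\,.
\]
Using \eqref{eq:sup} with $p=4$, Doob's inequality, and $\E\zeta_n^2\le1$, we
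obtain
\[
 \E\sup_{t\le e^{1-n}}|D_n(t)|^2\lesssim\lambda_n^{-4}e^{2\kappa n}
 +\lambda_n^{-2}e^{-n}\lesssim e^{-2(1+\kappa)n}\,.
\]
Hence, almost surely, this supremum of $|D_n|$ is at most $e^{-(1+\kappa/2)n}$
for all large $n$. The total variation of $\chi_n^2$ does not depend on $n$, so
for such $n$ an integration by parts gives
\[
 \Bigl|\int_0^t\chi_n^2(\zeta_n^2-1)\,ds\Bigr|\lesssim e^{-(1+\kappa/2)n}\,.
\]
The left side vanishes unless $e^{-n-1}<t$. Summing over $n$ yields
$t|m(t)|\lesssim t^{1+\kappa/2}$ for all small $t$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:noise}}

Let $\sigma_0$ be the minimum of $e^{-n_0}$ and the infimum of those $t>0$ at
which either $|m(t)|>t^{4b}$, or $|\zeta_n(t)|>t^{-b/2}$ for some $n$ with
$t\in I_n$. Since $4b<\kappa/2$, Lemma~\ref{lem:time} shows that this stopping
time is almost surely positive. Let $t\le\sigma_0$. Then \eqref{eq:m} holds by
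definition, and \eqref{eq:Z-strong} follows from \eqref{eq:P}.

The remaining bounds come from oscillation in space. For $s\ge0$ and $k\in\R^3$,
the inequality $1+|k|\le(1+|l|)(1+|l+k|)$ and Plancherel's theorem give
\begin{equation}\label{eq:osc}
 \|e^{ik\cdot\xi}f\|_{H^{-s}}\lesssim(1+|k|)^{-s}\|f\|_{H^s}\,.
\end{equation}
On $I_n$ we have $\mu_n^{-1/8}\asymp t^{2b}$. Applying \eqref{eq:osc} with
$s=\frac18$ to $Q^\pm_{n,j}$ and to $Q^\pm_{n,j}\otimes V$ proves
\eqref{eq:Z-weak}.

For the residual, note that the phases $\lambda_nk_j\cdot x$ do not depend on
time in the original variables. The term in which $\Delta$ falls entirely on the
phase cancels $\lambda_n^2p_n$. Therefore
\[
 R=\sum_{n,j,\pm}\zeta_n\,e^{\pm i\mu_nk_j\cdot\xi}
 \bigl(\partial_\tau-L_0\mp2i\mu_nk_j\cdot\nabla\bigr)Q^\pm_{n,j}\,.
\]
By \eqref{eq:osc} with $s=\frac98$, each term has $H^{-9/8}$ norm
$\lesssim|\zeta_n|\mu_n^{-1/8}\lesssim t^b$.

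Finally, expand $Z\otimes Z$ using \eqref{eq:P}. There are boundedly many terms,
with frequencies $\pm\mu_nk_j\pm\mu_{n'}k_{j'}$ and $|n-n'|\le1$. By the choice
of the $k_j$, and since $\mu_{n+1}/\mu_n=e^{1/2+\kappa}$, such a frequency has
length $\gtrsim\mu_n$ unless $n=n'$, $j=j'$ and the signs are opposite. By
\eqref{eq:osc}, the oscillating terms have $H^{-1/8}$ norm
$\lesssim t^{-b}t^{2b}$. The other terms add up to
\[
 \sum_{n,j}\zeta_n^2\bigl(Q^+_{n,j}\otimes Q^-_{n,j}
 +Q^-_{n,j}\otimes Q^+_{n,j}\bigr)
 =\Theta\sum_jA_j^2\,d_j\otimes d_j+O_{L^2}(t^{\kappa-b})\,.
\]
Applying $-\Pi\Div$ and using \eqref{eq:stress} completes the proof of
\eqref{eq:Z-stress}.\qed

\section{Appendix}\label{sec:appendix}

We use the following result of Albritton, Bru\'e and Colombo. It is
\cite[Thm~1.3]{ABC}, the profile being the vortex ring constructed in Sections~2
and~3 of that paper.

\begin{thm}\label{thm:ABC}
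There is a divergence-free $U_*\in C_c^\infty(\R^3;\R^3)$, axisymmetric without
swirl, such that $L_0+2\CB(U_*,\cdot)$ has an eigenvalue with positive real part,
with a divergence-free eigenfunction in $\bigcap_kH^k$.
\end{thm}

\begin{proof}[Proof of Lemma~\ref{lem:profile}]
The semigroup generated by $L_0$ is
\[
 (S_0(\tau)V)(\xi)=e^{\tau/2}\bigl(e^{(e^\tau-1)\Delta}V\bigr)(e^{\tau/2}\xi)\,.
\]
It satisfies $\|S_0(\tau)\|_{L^2\to L^2}\le e^{-\tau/4}$, as well as
\begin{equation}\label{eq:smoothing}
 \|S_0(\tau)\|_{H^s\to H^{s'}}\lesssim\tau^{-(s'-s)/2}\,,\qquad
 s\le s'\,,\quad0<\tau\le2\,.
\end{equation}
The operator $K\coloneqq2\CB(U_*,\cdot)$ is bounded from $H^s$ to $H^{s-1}$ for
every $s$. For $\theta\in[0,1]$, iterating
\begin{equation}\label{eq:dyson}
 S_\theta(\tau)=S_0(\tau)+\theta\int_0^\tau S_0(\tau-\tau')KS_\theta(\tau')\,d\tau'
\end{equation}
constructs the semigroup of $L_0+\theta K$ on every $H^s$, and shows that
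$S_\theta(1)$ is norm continuous in $\theta$. It also gives \eqref{eq:smoothing}
for $S_\theta$, first when $s'-s<1$ and then in general by the semigroup
property.

By Rellich's theorem, $K\colon L^2\to H^{-3/2}$ is compact. Dominated convergence
in \eqref{eq:dyson} shows that $S_\theta(1)-S_0(1)$ maps weakly null sequences in
$H$ to strongly null ones, so it is compact. Consequently, outside the closed
disc of radius $e^{-1/4}$, the spectrum of $S_\theta(1)$ consists of isolated
eigenvalues of finite multiplicity. Let $\varrho(\theta)$ be the maximum of
$e^{-1/4}$ and the spectral radius of $S_\theta(1)$. The spectrum is upper
semicontinuous and such eigenvalues are stable \cite[Sec.~IV.3]{Kato}, so
$\varrho$ is continuous. We have $\varrho(0)<1$, and $\varrho(1)>1$ by
Theorem~\ref{thm:ABC}. We can thus choose $\theta$ with $\varrho(\theta)=e^a$ for
some $a\in(0,a_0]$. Set $\bar U\coloneqq\theta U_*$ and $S\coloneqq S_\theta$.

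The spectral radius formula gives
$\|S(\tau)\|_{L^2\to L^2}\lesssim e^{5a\tau/4}$. Together with the smoothing
estimate and the factorisation $S(\tau)=S(1)S(\tau-2)S(1)$ for $\tau\ge2$, this
proves \eqref{eq:semigroup}. An eigenspace of $S(1)$ for an eigenvalue of modulus
$e^a$ is finite-dimensional and invariant under $S$. It therefore contains an
eigenvector $\eta$ of the generator, with eigenvalue of real part $a$. By
smoothing, $\eta\in\bigcap_kH^k$.
\end{proof}

The next lemma combines Belinfante's symmetrisation of a stress tensor with
Nash's decomposition into rank-one tensors.

\begin{lem}\label{lem:stress}
Let $F\in C_c^\infty(\R^3;\R^3)$ satisfy $\int F=\int\xi\times F=0$. Then
\eqref{eq:stress} holds for some unit vectors $d_j$ and real $A_j\in C_c^\infty$.
\end{lem}

\begin{proof}
A function in $C_c^\infty$ with mean zero is the divergence of a field in
$C_c^\infty$. Summing over repeated indices, we can thus write
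$-F_i=\partial_j(X_{ij}+X'_{ij})$, with $X\in C_c^\infty$ symmetric and
$X'\in C_c^\infty$ antisymmetric. The condition $\int\xi\times F=0$ says that
$\int X'=0$. Hence $X'_{ij}=\partial_kN_{ijk}$, with
$N_{ijk}=-N_{jik}\in C_c^\infty$. The symmetric tensor
$\Gamma_{ij}\coloneqq X_{ij}+\partial_k(N_{ikj}+N_{jki})$ then satisfies
$\Div\Gamma=-F$.

Let the $d_j$ be the basis vectors $e_i$ and the six vectors
$e_{ik}^\pm\coloneqq(e_i\pm e_k)/\sqrt2$, $i<k$. Every symmetric matrix $B$
satisfies
\begin{align*}
 I+B&=\sum_i\bigl(\tfrac13+B_{ii}\bigr)e_i\otimes e_i
 +\sum_{i<k,\pm}\bigl(\tfrac13\pm B_{ik}\bigr)e_{ik}^\pm\otimes e_{ik}^\pm\\
 &\eqqcolon\sum_jc_j(B)\,d_j\otimes d_j\,.
\end{align*}
Take $\psi\in C_c^\infty$ equal to $1$ on the support of $\Gamma$, and $\beta>0$
so large that $c_j(\Gamma/\beta)\ge\frac16$ everywhere. With
$A_j\coloneqq\psi\sqrt{\beta\,c_j(\Gamma/\beta)}$ we obtain
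$\sum_jA_j^2\,d_j\otimes d_j=\beta\psi^2I+\Gamma$. The claim follows because
$\Pi$ annihilates gradients.
\end{proof}

\begin{lem}\label{lem:L4}
Let $\sigma>0$ be a bounded stopping time. Suppose that $u$ is adapted, has paths
in $C([0,\sigma];H)\cap L^4((0,\sigma)\times\R^3)$, and solves \eqref{eq:NS} on
$(0,\sigma]$ with $u(0)=u_0$. Then $u$ is an energy solution on $[0,\sigma]$.
\end{lem}

\begin{proof}
The force $f\coloneqq-1_{t\le\sigma}\Pi\Div(u\otimes u)$ is adapted and lies in
$L^2_tH^{-1}$ almost surely. After localisation, \cite[Thms~4.2.4--4.2.5]{LR}
shows that the linear equation $d\hat u=(\Delta\hat u+f)\,dt+\Sigma\,dW$, with
$\hat u(0)=u_0$, has a solution in $C_tH\cap L^2_tH^1$ which obeys It\^o's formula
for $\|\hat u\|^2$. The difference $u-\hat u$ lies in $C([0,\sigma];H)$ and solves
the heat equation with zero data, so it vanishes. Finally, $\ip{f,u}=0$ whenever
$u\in H^1$, so It\^o's formula is \eqref{eq:energy} with equality.
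\end{proof}

The last lemma is the usual compactness argument of \cite{FG,MR}.

\begin{lem}\label{lem:compact}
Let $u_0\in H$ be deterministic. Let $u^N$ be adapted processes, with paths in
$C([0,\infty);H)\cap L^2_\loc([0,\infty);H^1)$, which satisfy \eqref{eq:energy}
with equality and solve
\[
 du^N=\bigl(\Delta u^N-\Pi(v^N\cdot\nabla u^N)\bigr)\,dt+\Sigma\,dW\,,\qquad
 u^N(0)=u_0\,,
\]
where at each time $v^N$ equals either $u^N$ or $\rho_N*u^N$. Then a subsequence
converges in law in $\CX$ to a Leray solution.
\end{lem}

\begin{proof}
The energy equality and the Burkholder--Davis--Gundy inequality give
\begin{equation}\label{eq:moments}
 \sup_N\E\Bigl(\sup_{t\le T}\|u^N(t)\|^2+\int_0^T\|\nabla u^N\|^2dt\Bigr)^p<\infty
\end{equation}
for all finite $T$ and $p\ge1$. The time derivative of
$u^N-\int_0^\cdot\Sigma\,dW$ is therefore bounded in probability in
$L^2(0,T;H^{-3})$, while $\int_0^\cdot\Sigma\,dW$ is a fixed continuous process
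in $H$. By the Arzel\`a--Ascoli and Rellich theorems and interpolation, the laws
of $u^N$ are tight in $\CX$. By Skorokhod's theorem we may assume, along a
subsequence and on a new probability space, that $(u^N,W_N)\to(u,W)$ almost
surely, where $W_N$ is the noise driving $u^N$. The increments of $W$ after time
$t$ are independent of $(u,W)$ up to time $t$, since this property passes to the
limit. By \eqref{eq:moments} and Fatou's lemma, $u$ has the regularity of a Leray
solution.

We have $\|v^N-u^N\|\lesssim N^{-1}\|\nabla u^N\|$, so $v^N\otimes u^N\to u\otimes
u$ in $L^1_\loc$ in probability. Approximating $\Sigma$ by operators of finite
rank with range in $C_c^\infty$, and using \eqref{eq:moments}, we also see that
$\Sigma^*u^N\to\Sigma^*u$ in $L^2(0,T;\ell^2)$ in probability. The stochastic
integrals in \eqref{eq:NS} and \eqref{eq:energy} therefore converge in
probability, locally uniformly in time. Thus $u$ solves \eqref{eq:NS}, and
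\eqref{eq:energy} follows from the lower semicontinuity of its left side.
\end{proof}

\end{document}
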